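# Synchronous reflected Brownian motions converge in every bounded smooth planar domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two reflected Brownian motions driven by the same noise in a bounded planar $C^2$ domain approach each other exponentially fast, whatever the number of holes. This answers a question of Burdzy, Chen and Jones. We also prove their conjecture that the Lyapunov exponent of the exterior of an obstacle is nonnegative and vanishes only for ellipses. We settle the critical case of the exterior of a disc, and the two-dimensional "Brownian earthworm" problem of Burdzy, Chen and Pal. The main tool is a sharp inequality for the harmonic flux between four boundary windows.

## 1. Introduction

Let $D\subset\mathbb R^2=\mathbb C$ be a domain with compact $C^2$ boundary and inward unit normal $n$. Given a planar Brownian motion $B$, the *synchronous coupling* is the pair of $\overline D$-valued processes

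$$X_t=x+B_t+\int_0^t n(X_s)\,dL^X_s,\qquad Y_t=y+B_t+\int_0^t n(Y_s)\,dL^Y_s,$$

where $L^X,L^Y$ are the boundary local times. In a convex domain $|X_t-Y_t|$ cannot increase. Reflection on a hole can increase it.

Let $P$ be the Poisson kernel of $D$, and let $h_A$ be the harmonic measure of $A\subset\partial D$. Off the diagonal of $\partial D\times\partial D$ define $\omega(dx,dy)=\partial_{n_x}P(x,y)\,dx\,dy$. For sets $A,A'$ at positive distance,

$$\omega(A,A')=\int_{A'}\partial_n h_A\,ds$$

is the flux between the windows $A$ and $A'$. The measure $\omega$ is symmetric and conformally invariant, and has positive density. In a half-plane the density is $1/(\pi|x-y|^2)$.

Let $\nu$ be the curvature of $\partial D$, positive for a disc. Let $\alpha(x,y)\in[0,\pi/2]$ be the angle between the tangent lines at $x$ and $y$. Burdzy, Chen and Jones [BCJ] introduced the Lyapunov exponent

$$\Lambda(D)=\int_{\partial D}\nu\,ds+\iint|\log\cos\alpha(x,y)|\,\omega(dx,dy)\in(-\infty,\infty].$$

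For bounded $D$ with $k$ holes, the first term is $2\pi(1-k)$.

### Previous results

Cranston and Le Jan [CL] studied convex domains. Burdzy and Chen [BC] proved that $|X_t-Y_t|\to0$ in polygonal domains and in "lip" domains. For smooth domains, the best result I know is the following.

**Theorem** ([BCJ, Theorems 1.1 and 1.2]). *Let $D$ be bounded and $C^4$. Assume that $\nu$ has finitely many zeros, all simple, and that $n$ takes each value a bounded number of times. If $\Lambda(D)>0$, then $t^{-1}\log|X_t-Y_t|\to-\Lambda(D)/(2|D|)$ almost surely. If $D$ has at most one hole, then $\Lambda(D)>0$.*

That paper also shows that $\Lambda=0$ for the exterior of a disc and, by an argument of Virág, for the exterior of an ellipse. The following questions were left open.

* [BCJ, Problem 2.1]. Is there a bounded domain in which $\limsup|X_t-Y_t|>0$ with positive probability? Is there one with $\Lambda(D)<0$?
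* [BCJ, Conjecture 2.5]. Is $\Lambda\ge0$ for the exterior of every simply connected obstacle, with equality only for discs and ellipses?
* [BCJ, Problem 2.6]. Does $|X_t-Y_t|\to0$ in the exterior of a disc?
* [BCP, Problem 1.3]. Burdzy, Chen and Pal proved that convergence fails in a flat three-dimensional torus with a small ball removed. Does it fail in dimension two?

### New results

Write $D_r$ for the torus $\mathbb R^2/(2\mathbb Z)^2$ with a closed disc of radius $r$ removed. Circles count as ellipses.

**Theorem 1.** *Let $D$ be a bounded planar $C^2$ domain, or let $D=D_r$ with $0<r<1/2$. Then $\Lambda(D)>0$, and for all starting points, almost surely,*

$$\limsup_{t\to\infty}\frac{\log\operatorname{dist}(X_t,Y_t)}{t}\le-\frac{\Lambda(D)}{2|D|}<0 .$$

No condition on the curvature or on the number of holes is needed. Under the hypotheses of [BCJ], their theorem now shows that this rate is always exact. Domains rougher than $C^2$ are not treated here.

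**Theorem 2.** *If $D$ is the exterior of a $C^2$ Jordan curve, then $\Lambda(D)\ge0$. Equality holds if and only if the curve is an ellipse.*

**Theorem 3.** *If $D$ is the exterior of an ellipse and $x\ne y$, then almost surely $X$ and $Y$ never meet, and*

$$\liminf_{t\to\infty}|X_t-Y_t|=0,\qquad \limsup_{t\to\infty}|X_t-Y_t|=\infty .$$

The sign of $\Lambda$ comes from a conformally invariant inequality.

**Theorem 4.** *Let $\Omega$ be the interior of a compact connected Riemann surface with nonempty boundary. Let $u:\partial\Omega\to S^1$ be a $C^1$ map of total degree $d$. Then*

$$\mathcal I(u):=\iint-\log\left|\frac{u(x)+u(y)}2\right|\,\omega(dx,dy)\ \ge\ \pi|d| .$$

*If $d>0$, equality holds if and only if $u$ extends holomorphically to $\Omega$. If $d<0$, the same holds with $\bar u$ in place of $u$.*

The classical degree bound for the Dirichlet energy, together with $-\log\cos\alpha\ge\frac12\sin^2\alpha$, gives only $\pi|d|/2$. That is not enough when there are many holes. On the disc, sharp degree bounds for the integrands $|u(x)-u(y)|^p$, $1<p\le4$, were recently proved in [MMS]. That proof uses sign patterns of Fourier coefficients which our integrand does not have.

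### Method

The method resembles the narrow escape analysis of Singer, Schuss and Holcman [SSH]. They transplant a boundary window conformally to the half-plane, where its singularities are explicit logarithms. They then use the fact that Green's flux identity survives the transplantation.

A domain with holes is not conformally equivalent to the half-plane. We use instead the map to the half-plane that *preserves the harmonic measures of two windows*. The flux identity then bounds a combination of window fluxes below by the energy of this map, and that energy is bounded below by the degree.

## 2. The four-window inequality

Let $\Omega$ and $u$ be as in Theorem 4, with $d>0$. We use a conformal metric in which each boundary component has a flat cylindrical collar. Let $\Gamma_\varepsilon$ be the union of the curves at distance $\varepsilon$ from $\partial\Omega$.

Recall that a proper holomorphic map from $\Omega$ to a disc extends analytically to $\partial\Omega$, by reflection. By Hopf's lemma, it restricts to an orientation-preserving covering on each boundary component.

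Choose four regular values of $u$. They cut $S^1$ into open arcs $I_1,\dots,I_4$, numbered counterclockwise. Put $E_j=u^{-1}(I_j)$ and $h_j=h_{E_j}$. Since $u$ is onto, $h_j>0$ in $\Omega$, and $\sum h_j=1$. The windows $E_j$ are separated by finitely many *junctions*. At each junction, two cyclically consecutive windows meet.

For $0<q<1$, put $\operatorname{Ent}(q)=-q\log q-(1-q)\log(1-q)$. The model windows on the boundary of the upper half-plane $\mathbb H$ are

$$J_1=(-\infty,0),\quad J_2=(0,q),\quad J_3=(q,1),\quad J_4=(1,\infty).$$

**Proposition 5.** *For every $q\in(0,1)$,*

$$q\,\omega(E_1,E_3)+(1-q)\,\omega(E_2,E_4)\ \ge\ \frac d\pi\operatorname{Ent}(q).\tag{1}$$

*Equality holds if and only if some proper holomorphic map $\Omega\to\mathbb H$ sends $E_j$ into $J_j$ for every $j$.*

*Proof.* **Step 1: an identity in the half-plane.** Let $k_j$ be the harmonic measure of $J_j$ in $\mathbb H$. For a tangent vector $v\in\mathbb C$ at $\zeta\in\mathbb H$, we have $\pi\,dk_j(v)=\operatorname{Im}(g_jv)$, where

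$$g_1=\frac1\zeta,\quad g_2=\frac q{\zeta(\zeta-q)},\quad g_3=\frac{1-q}{(\zeta-q)(\zeta-1)},\quad g_4=\frac{-1}{\zeta-1}.$$

Note that $qg_1g_3+(1-q)g_2g_4=0$, and that

$$qg_1\bar g_3+(1-q)g_4\bar g_2=\frac{2i\,q(1-q)(\zeta-q)\operatorname{Im}\zeta}{|\zeta(\zeta-q)(\zeta-1)|^2}.$$

Since $2\operatorname{Im}(av)\operatorname{Im}(bv)=\operatorname{Re}(a\bar b)|v|^2-\operatorname{Re}(abv^2)$, we obtain

$$q\,dk_1(v)\,dk_3(v)+(1-q)\,dk_2(v)\,dk_4(v)=-\rho(\zeta)|v|^2,\tag{2}$$

where

$$\rho(\zeta)=\frac{q(1-q)(\operatorname{Im}\zeta)^2}{\pi^2|\zeta(\zeta-q)(\zeta-1)|^2}>0 .$$

**Step 2: the transplantation.** For $z\in\Omega$, let $\zeta(z)\in\mathbb H$ be the apex of the triangle over $[0,1]$ with angle $\pi h_1(z)$ at $0$ and angle $\pi h_4(z)$ at $1$. (This parametrization of $\mathbb H$ by angles also appears in the theory of lozenge tilings [KO].) Explicitly,

$$\zeta=\frac{e^{i\pi h_1}\sin\pi h_4}{\sin\pi(h_1+h_4)} .\tag{3}$$

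The map $\zeta$ is smooth, and

$$k_1\circ\zeta=h_1,\qquad k_4\circ\zeta=h_4,\qquad (k_2+k_3)\circ\zeta=h_2+h_3 .$$

At each point of $\partial\Omega$, at least one of these three functions tends to $0$. Hence $\zeta:\Omega\to\mathbb H$ is proper.

We claim that its degree is $d$. Let $\epsilon=e^{2\pi i/3}$. The map $\Theta=k_1+\epsilon(k_2+k_3)+\epsilon^2k_4$ is an orientation-preserving diffeomorphism from $\mathbb H$ onto the open triangle with vertices $1,\epsilon,\epsilon^2$. Follow $\Theta\circ\zeta=h_1+\epsilon(h_2+h_3)+\epsilon^2h_4$ along curves close to $\partial\Omega$. It stays near a vertex, except near the junctions of types $E_1|E_2$, $E_3|E_4$ and $E_4|E_1$. There it moves to a neighbouring vertex while staying close to the joining side, forwards or backwards as $u$ does. The signed number of junctions of each type is $d$. So the total winding number about $0$ is $d$, proving the claim.

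**Step 3: the flux identity.** Define the vector field

$$F=q\,(k_3\circ\zeta)\nabla h_1+(1-q)\,(k_2\circ\zeta)\nabla h_4 .$$

The functions $h_1,h_4$ are harmonic, so (2) gives

$$\operatorname{div}F=-\rho(\zeta)|\nabla\zeta|^2 .\tag{4}$$

We show that $F$ is bounded. This is clear away from the junctions. At a junction, use polar coordinates $(r,\varphi)$ in the collar, with $0<\varphi<\pi$. By Schwarz reflection, each $h_j$ is one of $\varphi/\pi$, $1-\varphi/\pi$, $0$, plus a function that is smooth up to the boundary and vanishes there. Thus, for small $r$:

* the two adjacent windows satisfy $h_j\ge c\sin\varphi$ and $|\nabla h_j|\le C/r$;
* the other two satisfy $h_j\le Cr\sin\varphi$ and $|\nabla h_j|\le C$.

Now consider the four types of junction.

* At $E_2|E_3$, both $\nabla h_1$ and $\nabla h_4$ are bounded.
* At $E_4|E_1$, both $k_2\circ\zeta$ and $k_3\circ\zeta$ are at most $h_2+h_3\le Cr$.
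* At $E_1|E_2$, the gradient $\nabla h_4$ is bounded. Also $\sin\pi(h_1+h_4)\ge2\min(h_1,h_2)\ge c\sin\varphi$, so $|\zeta|\le Cr$ by (3). Since $k_3$ is smooth near $0$ and vanishes there, $k_3\circ\zeta\le Cr$.
* At $E_3|E_4$, symmetrically, $\nabla h_1$ is bounded, $|\zeta-1|\le Cr$, and $k_2\circ\zeta\le Cr$.

In every case $F$ is bounded.

Next we find the boundary values of $F\cdot n$. On $E_1\cup E_4$ we have $h_2+h_3\to0$, so $F\to0$. At a point of $E_2\cup E_3$, put $p_1=\partial_nh_1$ and $p_4=\partial_nh_4$. Both are positive by Hopf's lemma. By (3),

$$\zeta\to\xi:=\frac{p_4}{p_1+p_4}\in(0,1).$$

The inequality $\xi>q$ is equivalent to $qp_1<(1-q)p_4$. In that case $(k_2,k_3)\circ\zeta\to(0,1)$. If $\xi<q$, the limit is $(1,0)$. If $\xi=q$, then $qp_1=(1-q)p_4$ and $(k_2+k_3)\circ\zeta\to1$. In all three cases,

$$F\cdot n\to\min\{qp_1,(1-q)p_4\}.$$

Apply the divergence theorem to (4) inside $\Gamma_\varepsilon$, and let $\varepsilon\to0$. Monotone and bounded convergence give

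$$\int_\Omega\rho(\zeta)|\nabla\zeta|^2=\int_{E_2\cup E_3}\min\{qp_1,(1-q)p_4\}\,ds\ \le\ q\,\omega(E_1,E_3)+(1-q)\,\omega(E_2,E_4).\tag{5}$$

**Step 4: energy and degree.** Apply the equality in (5) to the model itself, where $E_j=J_j$ and $\zeta$ is the identity. This gives

$$2\int_{\mathbb H}\rho=\frac1\pi\int_0^1\min\Big\{\frac qx,\frac{1-q}{1-x}\Big\}dx=\frac{\operatorname{Ent}(q)}\pi .$$

In general $|\nabla\zeta|^2\ge2|\operatorname{Jac}\zeta|$, so $\rho(\zeta)\operatorname{Jac}\zeta$ is integrable by (5). The degree formula now yields

$$\int_\Omega\rho(\zeta)|\nabla\zeta|^2\ \ge\ 2\int_\Omega\rho(\zeta)\operatorname{Jac}\zeta=2d\int_{\mathbb H}\rho=\frac d\pi\operatorname{Ent}(q).\tag{6}$$

Together, (5) and (6) prove (1).

Suppose that equality holds. Equality in (6) makes $\zeta$ holomorphic. Equality in (5) gives $\xi\le q$ on $E_2$ and $\xi\ge q$ on $E_3$. For $j=1,4$ we have $k_j\circ\zeta\to1$ on $E_j$. Thus $\zeta(E_j)\subset\overline{J_j}$ for all $j$, with closures taken in $\mathbb R\cup\{\infty\}$. The boundary map is open, so $\zeta(E_j)\subset J_j$.

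Conversely, let $\zeta_0$ be a proper holomorphic map with $\zeta_0(E_j)\subset J_j$. Then $k_j\circ\zeta_0=h_j$, since both are bounded harmonic functions with the same boundary values off a finite set. Hence $\zeta=\zeta_0$, and (5) and (6) are equalities. ∎

## 3. Proof of Theorem 4

The case $d=0$ is trivial, and $\mathcal I(\bar u)=\mathcal I(u)$. So assume $d>0$.

**The inequality.** For $s\in[0,2\pi)$ and $\tau\in(0,\pi)$, cut the circle at

$$e^{is},\quad e^{i(s+\tau)},\quad -e^{is},\quad -e^{i(s+\tau)},$$

with $I_1$ the arc between the first two points. By Sard's theorem these are regular values for almost every $(s,\tau)$. Take $q=\cos^2(\tau/2)$. Comparing cross-ratios shows that a Möbius map from $\mathbb H$ to the unit disc sends each $J_j$ onto $I_j$.

Let $\beta(x,y)\in[0,\pi]$ be the angular distance between $u(x)$ and $-u(y)$. For fixed $x,y,\tau$, the set of $s$ with $(x,y)\in E_1\times E_3$ has measure $(\tau-\beta)_+$. Therefore

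$$m(\tau):=\int_0^{2\pi}\omega(E_1,E_3)\,ds=\iint(\tau-\beta)_+\,d\omega,\qquad \int_0^{2\pi}\omega(E_2,E_4)\,ds=m(\pi-\tau).$$

Integrating (1) over $s$ gives

$$q\,m(\tau)+(1-q)\,m(\pi-\tau)\ge2d\operatorname{Ent}(q).$$

We have $|u(x)+u(y)|/2=\sin(\beta/2)$, and Taylor's formula at $\pi$ gives

$$-\log\sin\frac\beta2=\int_0^\pi\frac{(\tau-\beta)_+}{4\sin^2(\tau/2)}\,d\tau .$$

Apply Tonelli's theorem and symmetrize under $\tau\mapsto\pi-\tau$:

$$\mathcal I(u)=\int_0^\pi\frac{m(\tau)}{4(1-q)}\,d\tau=\frac18\int_0^\pi\frac{q\,m(\tau)+(1-q)\,m(\pi-\tau)}{q(1-q)}\,d\tau\ \ge\ \frac d4\int_0^\pi\frac{\operatorname{Ent}(q)}{q(1-q)}\,d\tau .$$

The last integral equals $8\int_0^{\pi/2}(-\log\cos\theta)\sin^{-2}\theta\,d\theta$, which is $4\pi$ by integration by parts. Hence $\mathcal I(u)\ge\pi d$.

**The equality case.** Equality holds exactly when (1) is an equality for almost every $(s,\tau)$. By Proposition 5, this is so if $u$ extends holomorphically.

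Conversely, assume equality. Call a pair $(s,t)$ with $s\not\equiv t\pmod\pi$ *good* if there is a proper holomorphic map $f_{s,t}$ from $\Omega$ to the unit disc such that

$$f_{s,t}^{-1}(w)=u^{-1}(w)\qquad\text{for }w=\pm e^{is},\ \pm e^{it}.$$

By Proposition 5 and our choice of $q$, almost every pair is good.

Suppose two proper holomorphic maps $f,\tilde f$ to the disc have the same preimages of $w$ and of $-w$, where $|w|=1$. The functions $(w+f)/(w-f)$ and $(w+\tilde f)/(w-\tilde f)$ have positive real part in $\Omega$ and are imaginary on $\partial\Omega$. They have the same zeros and poles, all simple. Their quotient is holomorphic on $\overline\Omega$ and real on $\partial\Omega$, so it is a positive constant. This means that

$$\tilde f=M_a\circ f,\qquad M_a(z)=\frac{z+a}{1+\bar az},\qquad a\in(-1,1)\,w .$$

By Fubini's theorem, we can fix a good pair $(s,t)$ such that $(s,r)$ and $(t,r)$ are good for almost every $r$. Put $f=f_{s,t}$. For such $r$,

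$$f_{s,r}=M_a\circ f,\qquad f_{t,r}=M_b\circ f,\qquad a\in\mathbb Re^{is},\quad b\in\mathbb Re^{it}.$$

Evaluating on $u^{-1}(\pm e^{ir})$ shows that $M_b\circ M_a^{-1}$ fixes both points $\pm e^{ir}$. A Möbius map fixing two opposite points has a matrix with equal diagonal entries. Here those entries are $1-b\bar a$ and $1-\bar ba$. So $b\bar a$ is real, which forces $ab=0$. If $b=0$, then $M_a$ fixes the four points $\pm e^{is},\pm e^{ir}$, so again $a=0$.

Thus $f^{-1}(e^{ir})=u^{-1}(e^{ir})$ for almost every $r$. Since $f$ is a covering on $\partial\Omega$, we get $u=f$ on a dense subset of $\partial\Omega$, and hence everywhere on it. ∎

## 4. The sign of the Lyapunov exponent

By the theorems of Koebe and Kellogg, a planar domain with compact $C^2$ boundary is conformally equivalent to a circle domain, by a map that extends to a $C^1$ diffeomorphism of the closures. (We add the point $\infty$ to an exterior domain.) So Theorem 4 applies to $u=n^2$, the square of the complex number $n$. It also applies on $D_r$.

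We have $|u(x)+u(y)|/2=\cos\alpha(x,y)$ and $\pi d=\int\nu\,ds$. Hence

$$\Lambda(D)=\pi d+\mathcal I(n^2)\ \ge\ \pi(d+|d|)\ \ge\ 0 .\tag{7}$$

If $d<0$, then $\Lambda(D)=0$ exactly when $\bar n^2$ extends holomorphically.

**Bounded domains.** With $k$ holes, $d=2(1-k)$. If $k=0$, then $\Lambda\ge4\pi$. If $k=1$, then $\Lambda=\mathcal I(n^2)>0$, because $n^2$ is not constant. Let $k\ge2$. A holomorphic extension of $\bar n^2$ would be a proper map to the disc, so it would have positive degree on every boundary component. But $\bar n^2$ has degree $-2$ on the outer component. Hence $\Lambda(D)>0$.

**The perforated torus.** Here $d=-2$. Centre the disc at $0$, so that $\bar n^2=r^2/z^2$ on $|z|=r$. A holomorphic extension to $D_r$ would glue with $r^2/z^2$ on the disc to give an elliptic function. By the identity theorem, that function would equal $r^2/z^2$ on all of $\mathbb C$. This is impossible, so $\Lambda(D_r)>0$.

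**Proof of Theorem 2.** Again $d=-2$, and (7) gives the inequality. Let $g:\{|\zeta|>1\}\to D$ be conformal with $g(\infty)=\infty$, and put $G(w)=g'(1/w)$. The function $G$ is holomorphic in the unit disc, continuous and zero-free on its closure, and $G'(0)=0$. For $|w|=1$,

$$\bar n^2\big(g(1/w)\big)=w^2\,\overline{G(w)}/G(w).$$

Thus $\Lambda(D)=0$ if and only if this function is a Blaschke product of degree two. On the unit circle, these products are the functions $e^{i\theta}w^2\overline Q/Q$, where $Q$ is a polynomial of degree at most two with no zeros in the closed disc.

If the two expressions agree, the boundary values of $G/Q$ lie on a line, so $G/Q$ is constant. Since $G'(0)=0$, we get $G=c(1-\kappa w^2)$ with $|\kappa|<1$. Then $g(\zeta)=c(\zeta+\kappa/\zeta)+c_0$, and $\partial D$ is an ellipse. Conversely, for every ellipse $G$ has this form, and we may take $Q=G$. ∎

## 5. Convergence of the coupling

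We now finish the proof of Theorem 1. We prove the upper bound directly, which avoids the extra hypotheses of [BCJ]. The mechanism, a curvature term plus a projection at the end of each excursion, is the one identified in [BCJ]; see also [Bu].

Write $V=X-Y$. On the torus we lift the processes to the periodic planar domain, choosing the lifts so that $|V_0|=\operatorname{dist}(X_0,Y_0)$. Compactness is then understood modulo the lattice.

### 5.1 Standard facts

**(F1)** ([LS], [Sa].) For every $z\in\overline D$ and every continuous path $w$ with $w_0=0$, the Skorokhod equation $Z=z+w+\int n(Z)\,dL$ has a unique solution. The path $Z$ depends continuously on $(z,w)$, uniformly on compact time intervals. For fixed $w$ and $T$, the value $L_T$ is bounded uniformly in $z$. If $w$ is Lipschitz, so are $Z$ and $L$.

**(F2)** (See [BH], [Hs].) Reflected Brownian motion $Z$ is reversible for the uniform distribution. Its transition density converges uniformly to $1/|D|$. We have $\sup_z\mathbb E_zL_T^2<\infty$ and

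$$\mathbb E_{\rm unif}\int_0^Tf(Z)\,dL=\frac T{2|D|}\int_{\partial D}f\,ds .$$

Almost surely, $L$ is nonconstant on every open time interval in which $Z$ visits $\partial D$.

An *excursion interval* is an interval $(a,b)$ on which $Z\in D$, with $Z_a,Z_b\in\partial D$.

**(F3)** ([Hs], [CFY], [BCP, §2.3].) For every Borel function $\Psi\ge0$ vanishing on the diagonal,

$$\mathbb E_{\rm unif}\sum_{(a,b):\,0<a\le T}\Psi(Z_a,Z_b)=\frac T{2|D|}\iint\Psi\,d\omega .$$

We recall the classical proof of (F3), to show that $C^2$ regularity suffices. It is enough to take $\Psi=f\otimes g$, where $f,g\ge0$ are $C^2$ with disjoint supports. Let $\Delta F_\mu=2\mu F_\mu$ and $\Delta G=0$, with boundary values $f$ and $g$. For the two-sided stationary process, let $(a_t,b_t)$ be the excursion interval containing $t$. Reversibility, the Markov property and Green's formula give

$$\mathbb E\big[\mu e^{-\mu(t-a_t)}f(Z_{a_t})g(Z_{b_t})\big]=\frac\mu{|D|}\int_DF_\mu G=\frac1{2|D|}\int_{\partial D}(f\,\partial_nG-g\,\partial_nF_\mu)\,ds .$$

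By stationarity, the left side is the expected sum per unit time of $(1-e^{-\mu(b-a)})f(Z_a)g(Z_b)$. Let $\mu\to\infty$. The subharmonic functions $F_\mu$ decrease to $0$ in $D$ and vanish on $\partial D$ near $\operatorname{supp}g$. Comparison with local harmonic majorants gives $\partial_nF_\mu\downarrow0$ on $\operatorname{supp}g$, and (F3) follows.

### 5.2 A deterministic contraction estimate

For $x\in\partial D$ and $y\in\overline D$, the exterior ball condition gives

$$\langle x-y,n(x)\rangle\le C|x-y|^2.\tag{8}$$

Moreover, uniformly as $|x-y|\to0$,

$$\langle x-y,n(x)\rangle\le\big(-\tfrac12\nu(x)+o(1)\big)|x-y|^2 .\tag{9}$$

To see this, let $(s,t)$ be the tangential and normal coordinates of $y-x$, so that $t\ge\frac12\nu(x)s^2-o(s^2)$. If $t\ge\|\nu\|_\infty|x-y|^2$, then (9) is immediate. Otherwise $|t|=O(|x-y|^2)$, so $s^2=(1+o(1))|x-y|^2$, and (9) follows.

The process $V$ is continuous and has locally bounded variation. While $V\ne0$,

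$$d\log|V|=|V|^{-2}\big(\langle X-Y,n(X)\rangle\,dL^X+\langle Y-X,n(Y)\rangle\,dL^Y\big).\tag{10}$$

Once $V$ vanishes it stays zero, by uniqueness. So (8) gives, for $s\le t$,

$$|V_t|\le|V_s|\exp\big(C(L^X_t-L^X_s+L^Y_t-L^Y_s)\big).\tag{11}$$

For a solution $(Z,L)$ of the Skorokhod equation, define

$$A_T=\int_0^T\nu(Z)\,dL+\sum_{0<a<b<T}|\log\cos\alpha(Z_a,Z_b)|\in(-\infty,\infty],$$

where the sum runs over excursion intervals.

**Lemma 6.** *Fix a driving path $w$, and let $(Z,L)$ be the solution from $z$. Assume that $L$ is nonconstant on every open interval in which $Z$ visits $\partial D$. Let $X^m,Y^m$ be the solutions from $x_m\ne y_m$, where $x_m,y_m\to z$. Then*

$$\limsup_{m\to\infty}\ \log\frac{|V^m_T|}{|V^m_0|}\le-A_T .$$

*Proof.* We may assume that $V^m\ne0$ on $[0,T]$. By (F1), $X^m\to Z$ uniformly. The reflection terms $K^m=X^m-x_m-w$ converge uniformly and have uniformly bounded variation. If $N$ is a continuous extension of $n$, then $L^{X^m}=\int\langle N(X^m),dK^m\rangle$. Hence $L^{X^m}\to L$ uniformly. The same holds for $Y^m$. By (9) and (10), uniformly in $0\le s\le t\le T$,

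$$\log|V^m_t|-\log|V^m_s|\le-\int_s^t\nu(Z)\,dL+o(1).\tag{12}$$

We improve this near the ends of excursions. From now on $m$ is large and is omitted from the notation.

Fix finitely many excursion intervals $(a,b)$ with $0<a<b<T$, and fix $\eta\in(0,1/4)$. Their endpoints are distinct, by the assumption on $L$. For small $\delta$, the intervals $U=[t_0-\delta,t_0+\delta]$ around the endpoints $t_0$ are disjoint, lie in $(0,T)$, and satisfy $\int_U|\nu(Z)|\,dL\le\eta$.

On such an interval $U$, put $n_0=n(Z_{t_0})$, $e=V/|V|$ and $c=\langle e,n_0\rangle$. If $\delta$ is small and $m$ is large, then by continuity and (8), for $t\in U$:

* if $X_t\in\partial D$, then $|n(X_t)-n_0|\le\eta/2$ and $c_t\le\eta$;
* if $Y_t\in\partial D$, then $|n(Y_t)-n_0|\le\eta/2$ and $c_t\ge-\eta$.

Both $X$ and $Y$ visit $\partial D$ during $U$, because their local times converge to $L$. By the intermediate value theorem, there is a first time $\sigma\in U$ with $|c_\sigma|\le\eta$.

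*The start of an excursion, $t_0=a$.* We have $dc=|V|^{-1}\langle n_0-ce,dV\rangle$. While $\eta<c<1/2$, only $Y$ is reflected, so $dV=-n(Y)\,dL^Y$. Since $\langle n_0-ce,n(Y)\rangle>0$, this gives $dc\le0$. Symmetrically, $dc\ge0$ while $-1/2<c<-\eta$. So $|c|\le\eta$ on $[\sigma,a+\delta]$ (compare [BCP, Lemma 2.1]). For large $m$, neither path meets $\partial D$ during $[a+\delta,b-\delta]$, so $V$ is constant there. Therefore

$$|\langle e_{b-\delta},n(Z_a)\rangle|\le\eta .$$

*The end of the excursion, $t_0=b$.* Let $\mathbf t$ be a unit tangent at $Z_b$, and put $\alpha=\alpha(Z_a,Z_b)$. The last display gives

$$|\langle V_{b-\delta},\mathbf t\rangle|\le(\cos\alpha+\eta)|V_{b-\delta}| .$$

On the possibly empty interval $[b-\delta,\sigma)$, either $c>\eta$ throughout or $c<-\eta$ throughout. By symmetry assume the former, so that only $Y$ is reflected. The component $\langle V,n_0\rangle$ stays positive and decreases by at least $1/2$ per unit of $L^Y$. So $L^Y$ increases by at most $2|V_{b-\delta}|$, and $\langle V,\mathbf t\rangle$ changes by at most $\eta|V_{b-\delta}|$. Since $|c_\sigma|\le\eta$,

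$$|V_\sigma|\le\frac{\cos\alpha+2\eta}{\sqrt{1-\eta^2}}\,|V_{b-\delta}| .\tag{13}$$

Use (13) on the intervals $[b-\delta,\sigma]$ and (12) on the complementary intervals. Let $m\to\infty$, then $\eta\to0$. Finally, let the finite family increase to the family of all excursion intervals counted in $A_T$. ∎

### 5.3 Contraction from nearby points

Fix $0<\lambda<\Lambda(D)/(2|D|)$, which is possible by Section 4. Let $\mathcal G$ be the event

$$\limsup_{t\to\infty}t^{-1}\log\operatorname{dist}(X_t,Y_t)\le-\lambda .$$

**Lemma 7.** *There is $\varepsilon_1>0$ such that $\mathbb P_{x,y}(\mathcal G)\ge1/2$ whenever $\operatorname{dist}(x,y)\le\varepsilon_1$.*

*Proof.* Every excursion of duration less than $R$ that starts in $(0,T-R)$ is counted in $A_T$. Use (F2) and (F3), and let $T\to\infty$ and then $R\to\infty$. This gives

$$\liminf_{T\to\infty}T^{-1}\mathbb E_{\rm unif}A_T\ge\frac{\Lambda(D)}{2|D|}.$$

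Choose $T_0$ and $K_0$ with $\mathbb E_{\rm unif}(A_{T_0}\wedge K_0)>\lambda T_0$. The function $z\mapsto\mathbb E_z(A_{T_0}\wedge K_0)$ is bounded. With $\theta$ denoting the time shift,

$$A_{jT_0}\wedge jK_0\ \ge\ \sum_{i=0}^{j-1}(A_{T_0}\wedge K_0)\circ\theta_{iT_0}.$$

Take $j$ large and put $T=jT_0$, $K=jK_0$. The uniform convergence in (F2) gives

$$\inf_z\mathbb E_z(A_T\wedge K)>\lambda T .\tag{14}$$

Define $\xi_k=\max\{\log(|V_{kT}|/|V_{(k-1)T}|),-K\}$, with $\xi_k=-K$ if $V_{kT}=0$. By (11) and (F2), the second moments of the $\xi_k$ are bounded, uniformly in $k$ and in the starting points.

There is $\varepsilon_0>0$ such that

$$\mathbb E_{x,y}\xi_1\le-\lambda T\qquad\text{whenever }|x-y|\le\varepsilon_0 .\tag{15}$$

For $x=y$ this holds because $K>\lambda T$. If no such $\varepsilon_0$ existed, there would be counterexamples $x_m\ne y_m$ converging to a common point $z$. Lemma 6, uniform integrability and Fatou's lemma would then give $\limsup_m\mathbb E_{x_m,y_m}\xi_1\le-\mathbb E_z(A_T\wedge K)$. This contradicts (14).

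Consider the martingale $M_k=\sum_{i\le k}\big(\xi_i-\mathbb E[\xi_i\mid\mathcal F_{(i-1)T}]\big)$. Its increments are bounded in $L^2$, so $M_k/k\to0$ almost surely. By the Hájek–Rényi inequality for martingales,

$$\mathbb P(M_k>R+k\lambda T\text{ for some }k)\le C\sum_{k\ge1}(R+k\lambda T)^{-2}\le\tfrac12$$

for a sufficiently large $R$, independent of the starting points.

Put $\varepsilon_1=\varepsilon_0e^{-R}$ and suppose $|V_0|\le\varepsilon_1$. Outside the event just estimated, (15) and induction give, for every $k$,

$$\log|V_{kT}|\le\log\varepsilon_1+M_k-k\lambda T\le\log\varepsilon_0 .$$

Hence $\limsup_k(kT)^{-1}\log|V_{kT}|\le-\lambda$ with probability at least $1/2$. By (F2) and the Borel–Cantelli lemma, the local time increments over $[kT,(k+1)T]$ are almost surely $o(k)$. So (11) extends the bound to all times. ∎

### 5.4 Bringing the particles together

**Lemma 8.** *From any pair of starting points, some continuous driving path brings the two solutions arbitrarily close together.*

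*Proof.* For bounded $D$ we use a compactness version of the pursuit argument in [BCJ, Lemma 3.1]. Let $\mathcal R\subset\overline D\times\overline D$ be the closure of the set of reachable pairs. By (F1), every pair reachable from a point of $\mathcal R$ lies in $\mathcal R$. Let $\ell$ be the minimum over $\mathcal R$ of the intrinsic distance in $\overline D$, and suppose $\ell>0$.

Take a minimizing pair $(x,y)$ and a unit speed path $\gamma:[0,\ell]\to\overline D$ from $x$ to $y$. Drive the pair by $w=\gamma-x$. Then $X=\gamma$, and $Y$ is Lipschitz. At almost every time when $Y\in\partial D$, the velocity $\dot Y$ is tangential. Hence

$$|\dot Y|^2=1-(\dot L^Y)^2\quad\text{almost everywhere.}$$

The path $Y$ joins $y=X_\ell$ to $Y_\ell$, so its length is at least $\ell$. This forces $L^Y_\ell=0$. Thus $(X_\ell,Y_\ell)=(y,2y-x)$ is again a minimizing pair. Iterating, we find that $x+k(y-x)\in\overline D$ for all $k\ge0$. This contradicts boundedness, so $\ell=0$.

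For $D_r$, centre the disc at $0$, and let $v\in[-1,1]^2\setminus\{0\}$ represent $y-x$. The pair moves without reflection as long as $X$ avoids the open discs of radius $r$ about $0$ and $-v$. Since $r<1/2$, a lift of either closed disc meets at most one lift of the other. So the complement of the two open discs in the torus is path connected, and we can move $X$ to $rv/|v|$ without changing $v$.

Now drive in the direction $-v$. Then $X$ stays fixed, while $Y$ moves towards it through the points $rv/|v|+sv$, $0\le s\le1$. These points are at distance at least $1-r>r$ from every nonzero lattice point, so $Y$ reaches $X$. ∎

**End of the proof of Theorem 1.** Consider the probability that $\operatorname{dist}(X_t,Y_t)<\varepsilon_1$ for some $t$. By Lemma 8, (F1) and the full support of Wiener measure, it is a positive, lower semicontinuous function of $(x,y)$. By compactness it is bounded below by a positive constant.

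Lemma 7 and the strong Markov property now give $p:=\inf_{x,y}\mathbb P_{x,y}(\mathcal G)>0$. The event $\mathcal G$ is shift invariant, so

$$\mathbb P(\mathcal G\mid\mathcal F_t)=\mathbb P_{X_t,Y_t}(\mathcal G)\ge p .$$

By Lévy's zero–one law, $\mathcal G$ has probability one. Let $\lambda\uparrow\Lambda(D)/(2|D|)$ along a sequence. ∎

## 6. The critical case: proof of Theorem 3

For an ellipse, the holomorphic extension of $\bar n^2$ produces an exact conformal martingale.

After a similarity, $D=g(\{|\zeta|>1\})$, where $g(\zeta)=\zeta+\kappa/\zeta$ and $0\le\kappa<1$. Let $f=g^{-1}$, which is holomorphic near $\overline D$. The Schwarz function $S=1/f+\kappa f$ satisfies $S(z)=\bar z$ on $\partial D$. Differentiating along the boundary gives $S'n=-\bar n$.

Put $\Phi(z)=\bar z+S(z)$. In Itô's formula the local time term is $(\bar n+S'n)\,dL^X=0$, so

$$d\Phi(X)=d\bar B+S'(X)\,dB .$$

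Therefore $W=\Phi(X)-\Phi(Y)$ satisfies $dW=(S'(X)-S'(Y))\,dB$. It is a time-changed planar Brownian motion:

$$W_t=\widetilde B_{C_t},\qquad C_t=\int_0^t|S'(X_s)-S'(Y_s)|^2\,ds .$$

We need three facts.

**(a)** We have $\Phi(g(re^{i\theta}))=(r+r^{-1})(e^{-i\theta}+\kappa e^{i\theta})$, so $\Phi$ is injective on $\overline D$. Also $\Phi(z)=\bar z+\kappa z+o(1)$ at infinity, and the real-linear map $z\mapsto\bar z+\kappa z$ is invertible. Consequently, along any sequence of times, $|W|\to0$ if and only if $|V|\to0$, and $|W|\to\infty$ if and only if $|V|\to\infty$.

**(b)** The derivative $S'=(\kappa f^2-1)/(f^2-\kappa)$ is an injective function of $f^2$. Since $g$ is odd, $S'(x)=S'(y)$ only if $x=\pm y$.

**(c)** Almost surely, $X$ spends infinite time in each ring $\mathcal K_j=\{j\le\log|f|\le j+1\}$, $j\ge1$. Indeed, by Itô's formula and Skorokhod's lemma, $\log|f(X)|$ is a reflecting Brownian motion on $[0,\infty)$ run with the clock $\int_0^t|f'/f|^2(X_s)\,ds$. If this clock were bounded, $X$ would be bounded. The clock rate would then be bounded below, a contradiction. So the clock diverges, and $X$ spends infinite clock time in $\mathcal K_j$. The rate is bounded above, which proves (c).

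By (a), $W_0\ne0$. So $\widetilde B$ never hits $0$, and $X$ and $Y$ never meet.

We claim that $C_\infty=\infty$ almost surely. On the event $\{C_\infty<\infty\}$, the process $W$ stays in a compact subset of $\mathbb C\setminus\{0\}$. By (a), there is then an integer $N$ with $1/N\le|V_t|\le N$ for all $t$. Choose $j$ so that $|z|>N$ on $\mathcal K_j$. By (b), $|S'(x)-S'(y)|$ has a positive minimum on the compact set

$$\{(x,y)\in\mathcal K_j\times\overline D:\ 1/N\le|x-y|\le N\}.$$

Then (c) gives $C_\infty=\infty$, a contradiction. This proves the claim.

Thus $W$ runs through the whole path of $\widetilde B$. Planar Brownian motion is unbounded and neighbourhood recurrent, so $\liminf|W_t|=0$ and $\limsup|W_t|=\infty$. By (a), the same holds for $|X_t-Y_t|$. ∎
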